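\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bY}{\mathbf{Y}}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Intersections of regular subsets of the reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study intersections of subsets of $[0,1]^d$ that are recognized by B\"uchi automata in pairwise multiplicatively independent bases. We show that rational subspaces are the only obstruction to transversality, and we give an exact formula for the largest size of such an intersection at small scales. The result also holds for sets invariant under multiplication by the bases. It therefore extends Furstenberg's intersection conjecture, proved on the line by Shmerkin and by Wu, to every dimension and any number of bases. It follows from a formula for the slices of a product of regular sets in an arbitrary direction, with no separation or Diophantine hypothesis. As an application, the first $N$ rows of Pascal's triangle contain $N^{1+o(1)}$ entries coprime to $30$.
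\end{abstract}

\maketitle

\section{Introduction}

This paper is about how much sets of real vectors can overlap when they are defined by automata in different bases. We show that such sets behave as if they were in general position, apart from obstructions carried by rational subspaces, and we compute the effect of these obstructions exactly. The main tool is the growth of Shannon entropy under addition.

A B\"uchi automaton reads an infinite word one letter at a time while moving among finitely many states. It accepts the word if some run visits an accepting state infinitely often. For an integer $k\ge2$, put $[k]=\{0,\dots,k-1\}$, and define $\nu_k\colon([k]^d)^\omega\to[0,1]^d$ by $\nu_k(a_1a_2\cdots)=\sum_ja_jk^{-j}$.

\begin{defn}
Let $X=\nu_k(\Omega)$, where $\Omega\subseteq([k]^d)^\omega$ is nonempty. We say that $X$ is \emph{$k$-regular} if $\Omega$ can be taken to be the language of a B\"uchi automaton, and \emph{$k$-invariant} if $\Omega$ can be taken to be closed under deleting the first letter. In either case we call $X$ a \emph{$k$-set}.
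\end{defn}

A nonempty closed subset of the torus $\R^d/\Z^d$ that is mapped into itself by multiplication by $k$ lifts to a $k$-invariant set.

Bell and Block Gorman \cite{BBG23} studied the sparse regular sets, which among closed regular sets are those of Hausdorff dimension zero. They related sparsity to tameness of expansions of $(\R,<,+)$. Using the $S$-unit theorem, they also proved that sparse subsets of $[0,1]^d$ in multiplicatively independent bases have finite intersection (see \cite{AB23} for the integers). For sets of positive dimension, analogues of Cobham's theorem such as \cite{CLR15} say when a $k$-regular set can equal an $\ell$-regular set, but they do not bound the overlap.

On the line, the expected bound was formulated by Furstenberg \cite{Fur70}. He conjectured that if $X_1,X_2\subseteq[0,1]$ are closed and invariant in multiplicatively independent bases, then
\[
d_H\big(X_1\cap(\lambda X_2+z)\big)\le\max\{0,\ d_H(X_1)+d_H(X_2)-1\}\qquad(\lambda\ne0),
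\]
where $d_H$ is Hausdorff dimension. This was proved by Shmerkin \cite{Shm19} and by Wu \cite{Wu19}, and again by Austin \cite{Aus22}. In $\R^d$ the obvious analogue is false: two sets of small dimension may share a line segment. The correct statement has to take account of slices.

\begin{defn}
Let $X\subseteq\R^D$ be bounded and nonempty, and let $L\subseteq\R^D$ be a linear subspace. Let $N_\delta(X,L)$ be the maximum, over $z\in\R^D$, of the number of cubes of the $\delta$-grid that contain a point of $X$ within distance $\delta$ of $L+z$. The \emph{slice dimension} of $X$ along $L$ is
\[
\sigma(X,L)=\limsup_{\delta\to0}\frac{\log N_\delta(X,L)}{\log(1/\delta)}.
\]
\end{defn}

Write $d_B$ for upper box dimension. Then $\sigma(X,\R^D)=d_B(X)$, and $d_B(X\cap(L+z))\le\sigma(X,L)$ for every $z$. A subspace is \emph{rational} if it is spanned by integer vectors.

\begin{theoremA}[Theorem \ref{thm:intersection}]\label{A}
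Let $k_1,\dots,k_m\ge2$ be pairwise multiplicatively independent integers, and let $X_i\subseteq[0,1]^d$ be a $k_i$-set for each $i$. Put
\begin{equation}\label{eq:beta}
\beta=\max_U\Big(\sum_{i=1}^m\sigma(X_i,U)-(m-1)\dim U\Big),
\end{equation}
where $U$ ranges over the rational subspaces of $\R^d$. Then for all nonzero $\lambda_i\in\R$ and all $z_i\in\R^d$,
\[
d_B\Big(\bigcap_{i=1}^m(\lambda_iX_i+z_i)\Big)\le\beta .
\]
The exponent is exact in the following sense. For fixed $\lambda_i$, as the $z_i$ vary, the largest size of a $\delta$-separated set lying within $\delta$ of every $\lambda_iX_i+z_i$ is $\delta^{-\beta+o(1)}$.
\end{theoremA}

Each quantity $\sigma(X_i,U)$ involves only one base. When $d=1$, the only subspaces are $0$ and $\R$, and we recover Furstenberg's bound.

Theorem \ref{A} is a case of a formula for all slices of a product. Call a subspace of $\R^{d_1}\times\dots\times\R^{d_m}$ \emph{special} if it has the form $V_1\times\dots\times V_m$ with every $V_i\subseteq\R^{d_i}$ rational.

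\begin{theoremA}[Theorem \ref{thm:slices}]\label{B}
Let $m\ge1$, let $k_1,\dots,k_m\ge2$ be pairwise multiplicatively independent integers, and let $X_i\subseteq[0,1]^{d_i}$ be a $k_i$-set for each $i$. Then for every linear subspace $L$ of $\R^{d_1}\times\dots\times\R^{d_m}$,
\[
\sigma(X_1\times\dots\times X_m,L)=\max_{V\text{ special}}\Big(\sum_{i=1}^m\sigma(X_i,V_i)-\dim V+\dim(V\cap L)\Big).
\]
\end{theoremA}

That the left side is at least the right side is the pigeonhole principle. The theorem says that no slice is large for any other reason. Special subspaces thus play a role like that of vanishing subsums in the $S$-unit theorem. Since regular sets in multiplicatively dependent bases can be grouped into one factor, the theorem covers every finite product of regular sets. It has content already for $m=1$, where it reduces slices in irrational directions to slices in rational directions.

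The following consequences can be stated without automata.

\begin{theoremA}[Corollaries \ref{cor:pascal} and \ref{cor:manifold}]\label{C}\leavevmode
\begin{enumerate}
\item Among the entries in the first $N$ rows of Pascal's triangle, $O(N^{1.216})$ are coprime to $6$, and $N^{1+o(1)}$ are coprime to $30$.
\item The set of $x$ such that $x$, $x^2$ and $x^3$ all lie in the middle-thirds Cantor set has Hausdorff dimension zero.
\end{enumerate}
\end{theoremA}

We now describe the closest earlier work. Slices of invariant subsets of the plane in irrational directions were bounded by Shmerkin \cite{Shm19}, following Hochman's theorem on projections of the Sierpi\'nski gasket \cite{Hoc14}. Corso and Shmerkin \cite{CS24} extended Shmerkin's $L^q$ method to $\R^d$, for measures satisfying exponential separation and a non-saturation condition along lines. They deduced higher rank slicing theorems for products of invariant subsets of the line. We claim no novelty for Theorem \ref{A} when $d=1$, or for Theorem \ref{B} in the plane. To our knowledge the general formulas are new. They allow both saturation and failure of exponential separation. Versions of the one-dimensional results for integers appear in \cite{BY21,GMR24}.

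The proof does not use these theorems, but it borrows several ideas. Magnifying a large slice at a random point is Furstenberg's idea \cite{Fur70}, and averaging entropy over scales comes from \cite{HS12}. The passage from lack of entropy growth to very close collisions is Hochman's \cite{Hoc14,Hoc15}; see \cite{JR21} for ergodic measures on the line. Lemma \ref{lem:growth} is a form of his inverse theorem for summands that are only nearly independent. Its proof combines the Kaimanovich--Vershik inequality \cite{KV83}, conditionally independent copies as in \cite{Tao10}, and a decomposition into two-point measures as in \cite{Var19}. Our use of approximate integer relations is related to \cite{Hoc14,Rap22}.

The argument is organized around one further idea, which is to replace $L$ by a subspace that is extremal in two ways. Section \ref{sec:prelim} constructs such a \emph{critical} subspace. Section \ref{sec:growth} uses one of its extremal properties to produce many very close collisions. Section \ref{sec:rational} uses the other to show that it is special. Section \ref{sec:apps} contains the applications.

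\subsection{Background on automata theory}
A \emph{factor} of a word is a finite block of consecutive letters. For a finite word $w=a_1\cdots a_n$ over $[k]^d$, write $0.w=\sum_{j\le n}a_jk^{-j}$. We need only one property of $k$-sets.

\begin{lem}\label{lem:early}
Suppose that $\Omega$ is recognized by a B\"uchi automaton or is closed under deleting the first letter. Then there is $c$ such that, for each factor $w$ of an element of $\Omega$, some element of $\Omega$ begins with $vw$ for a word $v$ of length at most $c$.
\end{lem}
\begin{proof}
In the second case take $c=0$. In the first, take an accepting run on a word containing $w$, and replace the part before $w$ by a shortest path from an initial state to the same state.
\end{proof}

\subsection{Background on fractal dimensions}
We write $|\cdot|$ for the Euclidean norm and $|\cdot|_\infty$ for the maximum norm. Multiplying the grid size or the distance to $L+z$ by a constant changes $N_\delta(X,L)$ by a bounded factor. If $U\subseteq V$, then the $\delta$-neighborhood of a bounded part of a translate of $V$ is covered by $O(\delta^{\dim U-\dim V})$ such neighborhoods of translates of $U$. Hence
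\begin{equation}\label{eq:cover}
N_\delta(X,U)\le N_\delta(X,V)=O\big(\delta^{\dim U-\dim V}N_\delta(X,U)\big).
\end{equation}
In particular $\sigma(X,V)\le\dim V$. Recall also that $d_H\le d_B$, and that the Hausdorff dimension of a countable union is the supremum of the dimensions of its members.

\subsection{Background on entropy}
Logarithms are to base $2$. All random variables take finitely many values. We use the chain rule and the standard inequalities for entropy $H$ and mutual information $I$; see \cite{CT06}.

For $y\in\R^e$ and $j\in\N$, let $[y]_j=2^{-j}\lfloor2^jy\rfloor$, with the floor taken in each coordinate. If $S$ is a random vector and $\mathbb E|S-y|=O(2^{-j})$ for some fixed $y$, then $H([S]_j)=O_e(1)$. This follows by comparison with the distribution on $\Z^e$ proportional to $2^{-|x|}$. The number of heads in $4^\ell$ fair coin tosses has entropy at least $\ell$, since no value has probability above $2^{-\ell}$.

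We often telescope. If $f\ge0$ is nondecreasing on $\{0,\dots,N\}$, then $\sum_j(f(j+\ell)-f(j))\le\ell f(N)$. If also $f(0)=0$, the increments of $f$ are $O(1)$, and $j$ takes all but $c$ of the values $0,\dots,N-\ell$, then
\begin{equation}\label{eq:telescope}
\sum_j\big(f(j+\ell)-f(j)\big)=\ell f(N)+O(\ell(\ell+c)).
\end{equation}

\subsection{Background on rotations and exponential sums}
The \emph{upper Banach density} of $E\subseteq\N$ is $\limsup_{T\to\infty}\max_s|E\cap[s,s+T)|/T$. The first fact below follows from unique ergodicity of minimal rotations. The second follows from the Tur\'an--Nazarov inequality \cite{Naz93} and the linear independence of distinct exponential functions.

\begin{fact}\label{fact:rotation}
Let $\alpha\in\R^m/\Z^m$, let $G$ be the closure of $\N\alpha$, and let $B\subseteq G$ be closed. Then the upper Banach density of $\{t:t\alpha\in B\}$ is at most the Haar probability measure of $B$ in $G$.
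\end{fact}

\begin{fact}\label{fact:nazarov}
Let $m\ge2$ and let $\tau_1,\dots,\tau_m$ be distinct positive reals. There is $C$ such that, for all $\eps>0$ and all reals $c_1,\dots,c_m$ not all zero, the set
\[
\Big\{x\in[0,1]:\Big|\sum_ic_i\tau_i^x\Big|\le\eps\max_i|c_i|\Big\}
\]
has Lebesgue measure at most $C\eps^{1/(m-1)}$.
\end{fact}

\section{Preliminaries on slices}\label{sec:prelim}

Fix $k_i$ and $X_i=\nu_{k_i}(\Omega_i)$ as in Theorem \ref{B}, with $\Omega_i$ as in Lemma \ref{lem:early}. Let $\calL_i$ be the set of factors of elements of $\Omega_i$. Put $X=\prod_iX_i$, $D=\sum_id_i$ and $R=\max_ik_i$, and regard each $\R^{d_i}$ as a coordinate subspace of $\R^D$. Implied constants may depend on these data.

We read the digits in the different bases at speeds that keep their scales comparable. For $t\in\N$, write
\[
t/\log k_i=n_i(t)+\theta_i(t),\qquad n_i(t)\in\N,\quad0\le\theta_i(t)<1,
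\]
so that $2^t=k_i^{n_i(t)}k_i^{\theta_i(t)}$. For $s\le t$, let $W(s,t)$ be the set of tuples $w=(w_1,\dots,w_m)$ in which $w_i\in\calL_i$ has length $n_i(t)-n_i(s)$. We call these tuples \emph{words}. The \emph{position} of $w\in W(s,t)$ is
\[
q_s(w)=\big(k_i^{\theta_i(s)}\cdot0.w_i\big)_{i\le m}\in[0,R]^D .
\]
A word $w\in W(s,t)$ has a segment $w[t_1,t_2)\in W(t_1,t_2)$ whenever $s\le t_1\le t_2\le t$. Directly from the definitions,
\begin{equation}\label{eq:concat}
q_s(w)=q_s(w[s,t_1))+2^{s-t_1}q_{t_1}(w[t_1,t)).
\end{equation}
Reading each $w_i$ as an integer vector, we also see that for $w,w'\in W(t,t+n)$,
\begin{equation}\label{eq:lattice}
q_t(w)-q_t(w')=2^{-n}\sum_ik_i^{\theta_i(t+n)}\Delta_i,\qquad\Delta_i\in\Z^{d_i},\quad|\Delta_i|_\infty\le R2^n .
\end{equation}

\begin{defn}
For a subspace $L\subseteq\R^D$, let $M_n(L)$ be the maximum, over $t\in\N$ and $z\in\R^D$, of the number of $w\in W(t,t+n)$ such that $q_t(w)$ is within $2^{-n}$ of $L+z$.
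\end{defn}

If the distance $2^{-n}$ is replaced by $O(2^{-n})$, the count is $O(M_n(L))$, uniformly in $L$.

\begin{lem}\label{lem:rho}
The limit $\rho(L)=\lim_n\frac1n\log M_n(L)$ exists and has the following properties.
\begin{enumerate}
\item $\log M_n(L)\ge\rho(L)n-O(1)$.
\item If $U\subseteq V$, then $\rho(U)\le\rho(V)\le\rho(U)+\dim V-\dim U$.
\item Let $\calK$ be a compact set of subspaces, and suppose that $\rho<\beta$ on $\calK$. Then there is $\eta>0$ such that $\log M_n(L)\le(\beta-\eta)n+O_{\calK,\beta}(1)$ for all $n$ and all $L\in\calK$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that the position of $w\in W(t,t+n+n')$ is within $2^{-n-n'}$ of $L+z$. By \eqref{eq:concat}, there are $O(M_n(L))$ choices for $w[t,t+n)$, and then at most $M_{n'}(L)$ choices for the rest of $w$. Thus $CM_n(L)$ is submultiplicative in $n$, for a constant $C\ge1$ independent of $L$. This gives the limit and (1). Part (2) is proved like \eqref{eq:cover}.

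For (3), note that positions lie in a bounded set. So if every unit vector of $L'$ is within $2^{-n}$ of $L$, then $M_n(L')\le C'M_n(L)$, where $C'$ is independent of $n$, $L$ and $L'$. Given $L\in\calK$, choose $n$ with $\log(CC'M_n(L))<\beta n$. Submultiplicativity then gives a bound of the required form on a neighborhood of $L$. Finitely many such neighborhoods cover $\calK$.
\end{proof}

\begin{lem}\label{lem:compare}
For every subspace $L$ we have $N_{2^{-n}}(X,L)=O(M_n(L))$. If $V=\prod_iV_i$ is special, then
\[
N_{2^{-n}}(X,V)\asymp M_n(V)\qquad\text{and}\qquad\rho(V)=\sum_i\sigma(X_i,V_i).
\]
\end{lem}
\begin{proof}
Every point of $X$ is within $O(2^{-n})$ of $q_0(w)$ for some $w\in W(0,n)$. This proves the first claim.

Let $V$ be special. Clearly $N_{2^{-n}}(X,V)\asymp\prod_iN_{2^{-n}}(X_i,V_i)$. Consider the words $w\in W(t,t+n)$ whose positions are within $2^{-n}$ of $V+z$. Their $i$-th components have a common length $l$ with $k_i^{-l}\asymp2^{-n}$, and the points $0.w_i$ lie within $2^{-n}$ of one translate of $V_i$. Sort these components into boundedly many classes according to the word $v$ given by Lemma \ref{lem:early}. Within a class, choose for each $w_i$ a point of $X_i$ with an expansion beginning with $vw_i$. These points lie within $O(2^{-n})$ of a translate of $V_i$, and each cube of side $2^{-n}$ receives the points of only $O(1)$ words. So there are $O(N_{2^{-n}}(X_i,V_i))$ possibilities for $w_i$.

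It follows that $M_n(V)\asymp N_{2^{-n}}(X,V)\asymp\prod_iN_{2^{-n}}(X_i,V_i)$. The case of one factor shows that each $\sigma(X_i,V_i)$ is a limit, and the formula for $\rho(V)$ follows.
\end{proof}

\begin{defn}
A subspace $V\subseteq\R^D$ is \emph{critical} if
\begin{enumerate}[(i)]
\item $\rho(U)<\rho(V)$ for every proper subspace $U$ of $V$, and
\item $\rho(V')<\rho(V)+1$ for every $V'\supset V$ with $\dim V'=\dim V+1$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:critical}
For every subspace $L$ there is a critical $V$ with $\rho(L)=\rho(V)-\dim V+\dim(V\cap L)$.
\end{lem}
\begin{proof}
Put
\[
\psi(V)=\rho(V)-\dim V+\dim(V\cap L)=\rho(V)-\dim(V+L)+\dim L .
\]
By Lemma \ref{lem:rho}(2), $\psi(V)\le\rho(L)$ for all $V$, with equality for $V=L$. Among the subspaces giving equality, choose $V$ with $\dim(V+L)$ maximal and, subject to this, with $\dim V$ minimal.

If $U\subsetneq V$ and $\rho(U)=\rho(V)$, then $\psi(U)\ge\psi(V)$. So equality holds and $\dim(U+L)=\dim(V+L)$, against minimality. If $V'$ violates (ii), then $\psi(V')\ge\psi(V)$. So equality holds and $\dim(V'+L)=\dim(V+L)+1$, against maximality.
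\end{proof}

\section{Critical subspaces and entropy growth}\label{sec:growth}

In this section we fix a critical subspace $V$ other than $0$ and $\R^D$, and implied constants may depend on $V$. Put $\gamma=\rho(V)$ and $e=D-\dim V$. Identify $V^\perp$ isometrically with $\R^e$, and let $\pi\colon\R^D\to\R^e$ be the orthogonal projection. By Lemma \ref{lem:rho}(3) there is $\eta>0$ such that
\begin{align}
\log M_n(U)&\le(\gamma-\eta)n+O(1)&&\text{for all }U\subsetneq V,\label{eq:below}\\
\log M_n(V')&\le(\gamma+1-\eta)n+O(1)&&\text{for all }V'\supset V\text{ with }\dim V'=\dim V+1.\label{eq:above}
\end{align}
Fix $C_0$ such that, for all $t$ and $N$, at most $C_0M_N(V)$ words $w\in W(t,t+N)$ share a value of $[\pi q_t(w)]_N$.

Projecting a random word of duration $N$ loses at most about $\gamma N$ bits. The next lemma says that if it loses this much even after a nearly independent vector $Y$ is added, then $Y$ has little entropy.

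\begin{lem}\label{lem:growth}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $w\in W(t,t+N)$ and $Y\in2^{-N}\Z^e\cap[0,1)^e$ be jointly distributed random variables. Put
\[
Z=[\pi q_t(w)]_N,\qquad\iota=I(Y;w),\qquad\kappa=H(Y+Z)-H(w\mid Y)+\log(C_0M_N(V)).
\]
Then $\kappa\ge0$ and $H(Y)\le\eps N+C_\eps(\iota+\kappa+1)$.
\end{lem}
\begin{proof}
We have $H(Y+Z\mid Y)=H(Z\mid Y)\ge H(w\mid Y)-\log(C_0M_N(V))$, and so
\begin{equation}\label{eq:kappa}
0\le I(Y;Y+Z)\le\kappa .
\end{equation}
Since $H(Y)=H(Y\mid w)+\iota$ and $H(Y)\le eN$, it suffices to assume $H(Y\mid w)\ge\eps N$ and prove that $N=O_\eps(\iota+\kappa+1)$.

We use positive integer parameters depending only on $\eps$ and the fixed data. Choose $u\ge4(1+e\log3)/\eps$. Let $\ell$ be large in terms of $u$ and $\eps$, as specified in Step 3. Put $K=4^\ell$ and $r=\max\{u,2\ell\}$, and choose $b\ge4eK2^{e(r+1)}/\eps$. We may assume that $N\ge2(\ell+r)$.

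Let $\bY=(Y_1,\dots,Y_b)$ consist of copies of $Y$ that are conditionally independent given $w$. Thus each $(Y_a,w)$ has the law of $(Y,w)$. Put $S_a=Z+Y_1+\dots+Y_a$ and $S=S_b$. We estimate $H(S)$ from above and from below.

\smallskip\noindent\emph{Step 1: the upper bound.}
Write $Y_{<a}=(Y_1,\dots,Y_{a-1})$. Conditional independence gives
\[
I(Y_{<a};w,Y_a)=I(Y_{<a};w)\le(a-1)\iota .
\]
Now $H(S_{a-1})\ge H(S_a\mid Y_a)$, and $S_a$ is a function of $Z+Y_a$ and $Y_{<a}$. Using \eqref{eq:kappa}, we get
\begin{align*}
H(S_a)-H(S_{a-1})&\le I(Y_a;S_a)\le I(Y_a;Z+Y_a)+I(Y_a;Y_{<a}\mid Z+Y_a)\\
&\le\kappa+I(Y_{<a};w,Y_a)\le\kappa+b\iota .
\end{align*}
Also $H(S_1)=H(Y+Z)\le H(w)-\gamma N+\kappa+O(1)$, by Lemma \ref{lem:rho}(1). Hence
\begin{equation}\label{eq:upper}
H(S)\le H(w)-\gamma N+O_\eps(\iota+\kappa+1).
\end{equation}

\smallskip\noindent\emph{Step 2: one window of scales.}
Fix $j$ with $0\le j\le N-\ell-r$. Put $j'=j+\ell$, $w^-=w[t,t+j)$ and $w^+=w[t+j,t+j')$. The implied constants in this step do not depend on $u$, $\ell$, $r$ or $b$.

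Given $w$ and $\bY$, sample independently for each $a$ a vector $Y_a'$ from the conditional law of $[Y]_{j'+r}$ given the value of $w$ and the event $[Y]_{j'}=[Y_a]_{j'}$. Write $\bY'=(Y_a')_a$. Let $\Pi_a$ be the \emph{unordered} pair
\[
\Pi_a=\{[Y_a]_{j'+r},\,Y_a'\}=\{y_a,\,y_a+\xi_a\},
\]
where $\xi_a$ is lexicographically nonnegative. Then $|\xi_a|_\infty<2^{-j'}$, and $\xi_a$ lies in a fixed set of size at most $2^{e(r+1)}$. Call $a$ \emph{long} if $|\xi_a|_\infty>2^{-j'-u}$.

If there are $K$ long indices $a$ with a common value $\xi$ of $\xi_a$, let $J$ be the lexicographically first such set of $K$ indices. Otherwise put $J=\emptyset$ and $\xi=0$. Let $p_j$ be the probability that $J\ne\emptyset$, and put
\[
B=\#\{a\in J:[Y_a]_{j'+r}=y_a+\xi\},\qquad\calG=\big(w^-,\ (\Pi_a)_{a\le b},\ (Y_a)_{a\notin J}\big).
\]
Given $w$, the pairs $(Y_a,Y_a')$ are independent, and $[Y_a]_{j'+r}$ and $Y_a'$ are exchangeable. The set $J$ depends only on the $\Pi_a$. Therefore, given $w$ and $\calG$, the variable $B$ is the number of heads in $|J|$ fair coin tosses. By \eqref{eq:concat} and the inequality $K2^{-r}\le1$,
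\begin{equation}\label{eq:S}
S=g+2^{-j}\pi q_{t+j}(w^+)+B\xi+O(2^{-j'}),
\end{equation}
where $g$ is determined by $\calG$. We draw three conclusions.

First, given $\calG$, the expectation of $\big|(B-|J|/2)\xi\big|$ is $O(\sqrt K\,2^{-j'})=O(2^{-j})$. So $H([S]_j\mid\calG)=O(1)$, and
\begin{equation}\label{eq:first}
H([S]_{j'}\mid[S]_j)\ge H([S]_{j'}\mid[S]_j,\calG)\ge H([S]_{j'}\mid\calG)-O(1).
\end{equation}

Second, the law of $B$ gives
\begin{equation}\label{eq:second}
H(w^+,B\mid\calG)\ge H(w^+\mid\calG)+p_j\ell .
\end{equation}

Third, suppose that $\calG$ and $[S]_{j'}$ are known. By \eqref{eq:S}, the position $q_{t+j}(w^+)$ is within $O(2^{-\ell})$ of a known translate of $V+\R\xi$. This leaves $O(M_\ell(V+\R\xi))$ choices for $w^+$. Once $w^+$ is known as well, \eqref{eq:S} leaves $O(2^u)$ choices for $B$. By \eqref{eq:above} and Lemma \ref{lem:rho}(1),
\begin{align}
H(w^+,B\mid[S]_{j'},\calG)&\le(1-p_j)\log M_\ell(V)+p_j(\gamma+1-\eta)\ell+O(u)\notag\\
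&\le\log M_\ell(V)+p_j(1-\eta)\ell+O(u).\label{eq:third}
\end{align}

The difference of the left sides of \eqref{eq:second} and \eqref{eq:third} is at most $H([S]_{j'}\mid\calG)$. It remains to estimate $H(w^+\mid\calG)$. Since $\calG$ is a function of $(w^-,\bY,\bY')$,
\[
H(w^+\mid\calG)\ge H(w^+\mid w^-,\bY)-I(w;\bY'\mid\bY).
\]
By construction, $H(\bY'\mid\bY)\le bH([Y]_{j'+r}\mid[Y]_{j'})$ and $H(\bY'\mid w,\bY)=bH([Y]_{j'+r}\mid[Y]_{j'},w)$. Thus $I(w;\bY'\mid\bY)\le b\iota_j$, where $\iota_j=I([Y]_{j'+r};w\mid[Y]_{j'})$. Combining these estimates with \eqref{eq:first}, we obtain a constant $C_1$, independent of the parameters, such that
\begin{equation}\label{eq:window}
H([S]_{j+\ell}\mid[S]_j)\ge H(w^+\mid w^-,\bY)-b\iota_j+\eta\ell p_j-\log M_\ell(V)-C_1u .
\end{equation}

\smallskip\noindent\emph{Step 3: summing over the windows.}
We first bound $\sum_jp_j$ from below. Let $\phi_j$ be the probability that the index $1$ is long in window $j$. If $J=\emptyset$, then at most $K2^{e(r+1)}$ indices are long. So $b\phi_j\le bp_j+K2^{e(r+1)}$, which gives $p_j\ge\phi_j-\eps/(4e)$.

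If the index $1$ is not long, then $Y_1'$ leaves at most $3^e$ choices for $[Y_1]_{j'+u}$. In any case $[Y_1]_{j'}$ leaves at most $2^{eu}$ choices. Since $Y_1'$ and $Y_1$ are conditionally independent given $w$ and $[Y_1]_{j'}$,
\[
H([Y]_{j'+u}\mid[Y]_{j'},w)\le1+e\log3+eu\phi_j .
\]
By \eqref{eq:telescope}, the left sides sum to $uH(Y\mid w)-O_\eps(1)\ge u\eps N-O_\eps(1)$. The choice of $u$ gives $\sum_j\phi_j\ge3\eps N/(4e)-O_\eps(1)$. Hence
\[
\sum_jp_j\ge\frac{\eps N}{2e}-O_\eps(1).
\]

Now specify $\ell$ to be so large that $\log M_\ell(V)+C_1u\le(\gamma+\eta\eps/(4e))\ell$, and sum \eqref{eq:window} over $j$. The left sides sum to at most $\ell H(S)$, and $\sum_j\iota_j\le r\iota$. By \eqref{eq:telescope}, the terms $H(w^+\mid w^-,\bY)$ sum to
\[
\ell H(w\mid\bY)-O_\eps(1)\ge\ell(H(w)-b\iota)-O_\eps(1).
\]
Dividing by $\ell$, we find
\[
H(S)\ge H(w)-\gamma N+\frac{\eta\eps}{4e}N-O_\eps(\iota+1).
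\]
Comparison with \eqref{eq:upper} gives $N=O_\eps(\iota+\kappa+1)$.
\end{proof}

By definition, about $2^{\gamma n}$ words can have projections that agree to precision $2^{-n}$. We now show that essentially as many have projections that agree to a much higher precision.

\begin{prop}\label{prop:collisions}
Let $A\ge2$ be an integer, and let $E_n\subseteq\N$ be sets whose upper Banach densities tend to $0$. For every large $n$ there are $t\in\N$ with $t+n\notin E_n$ and a set $F\subseteq W(t,t+n)$ such that
\[
|F|\ge2^{\gamma n-o(n)}\qquad\text{and}\qquad\operatorname{diam}\pi q_t(F)=O(2^{-An}).
\]
\end{prop}
\begin{proof}
For each $T$, choose $s=s_T$ and a set of $M_T(V)$ words in $W(s,s+T)$ whose positions are within $2^{-T}$ of one translate of $V$. Let $w$ be uniformly distributed on this set, so that $H(w)=\gamma T+o(T)$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$. If $f(T,t)$ is bounded and is defined for all but boundedly many $t\in[s_T,s_T+T]$, put
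\[
\langle f\rangle=\lim_{T\to\mathcal U}\frac1T\sum_tf(T,t).
\]
This average is linear and monotone, and it is unchanged when $t$ is shifted by a constant. In each use of it, $n$ is fixed. Hence the sequence $h_n=\langle H(w[t,t+n))\rangle$ is subadditive, and $h_n=hn+o(n)$ for some $h\ge0$.

Write $P_{t,n}=\pi q_t(w[t,t+n))$. We claim that
\begin{equation}\label{eq:projection}
\langle H([P_{t,n}]_n)\rangle=(h-\gamma)n+o(n).
\end{equation}
The inequality $\ge$ holds because $H(w[t,t+n)\mid[P_{t,n}]_n)\le\log(C_0M_n(V))$. For the other inequality, recall that $\pi q_s(w)$ is constant up to $O(2^{-T})$. By \eqref{eq:concat}, the segment $w[s,t)$ therefore determines $P_{t,n}$ up to $O(2^{-n})$. So
\[
H(w[t,t+n)\mid[P_{t,n}]_n)\ge H(w[t,t+n)\mid w[s,t))-O(1).
\]
By \eqref{eq:telescope}, the average of the right side is $\gamma n-O(1)$. This proves \eqref{eq:projection}.

Put $N=(A-1)n$, and define
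\[
\tilde w=w[t+n,t+An),\qquad Q=[2^nP_{t,n}]_0,\qquad Y=[2^nP_{t,n}]_N-Q,\qquad Z=[\pi q_{t+n}(\tilde w)]_N .
\]
We apply Lemma \ref{lem:growth} to $(\tilde w,Y)$ conditioned on each value of $Q$. Both $Q$ and $Y$ are functions of $w[t,t+n)$. Hence
\begin{align*}
\langle I(Y;\tilde w\mid Q)\rangle&\le h_n+h_N-h_{An}=o(n),\\
\langle H(\tilde w\mid Y,Q)\rangle&\ge h_{An}-h_n=hN+o(n).
\end{align*}
By \eqref{eq:concat}, $Q+Y+Z=2^nP_{t,An}+O(2^{-N})$. As $Y+Z$ is bounded, $[P_{t,An}]_{An}$ leaves only $O(1)$ choices for the pair $(Q,Y+Z)$. So \eqref{eq:projection} gives
\[
\langle H(Y+Z\mid Q)\rangle\le\langle H([P_{t,An}]_{An})\rangle-\langle H([P_{t,n}]_n)\rangle+O(1)=(h-\gamma)N+o(n).
\]
Finally, $\log M_N(V)=\gamma N+o(n)$. Thus the quantities $\iota$ and $\kappa$ of Lemma \ref{lem:growth}, averaged over $Q$ and $t$, are both $o(n)$. Since the lemma holds for every $\eps$, we conclude that $\langle H(Y\mid Q)\rangle=o(n)$.

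The pair $(Q,Y)$ carries the same information as $[P_{t,n}]_{An}$. With \eqref{eq:projection}, this yields
\[
\langle H(w[t,t+n)\mid[P_{t,n}]_{An})\rangle\ge\gamma n-o(n).
\]
The entropy being averaged is $O(n)$, so the times with $t+n\in E_n$ contribute $o(n)$. Hence this entropy is at least $\gamma n-o(n)$ for some $T$ and some $t$ with $t+n\notin E_n$. Then at least $2^{\gamma n-o(n)}$ words in $W(t,t+n)$ share one value of $[\pi q_t(\cdot)]_{An}$.
\end{proof}

\section{Slices and special subspaces}\label{sec:rational}

We keep the notation of Section \ref{sec:growth} through the proof of Theorem \ref{thm:special}. Multiplicative independence is used only in the next lemma. It shows that a very close collision is usually a collision in each factor separately.

Put $A_0=m(D+1)$. Call $t\in\N$ \emph{$n$-resonant} if there are $\Delta_i\in\Z^{d_i}$ with $|\Delta_i|_\infty\le R2^n$ and
\[
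\Big|\sum_ik_i^{\theta_i(t)}\pi\Delta_i\Big|<2^{-A_0n}\max_i|\pi\Delta_i| .
\]

\begin{lem}\label{lem:resonant}
The set of $n$-resonant times has upper Banach density $O(2^{-n})$.
\end{lem}
\begin{proof}
If $m=1$, there are no resonant times. Let $m\ge2$, and let $G\subseteq\R^m/\Z^m$ be the closure of $\N\alpha$, where $\alpha=(1/\log k_i)_i$. The Lie algebra $\mathfrak g$ of $G$ is a rational subspace of $\R^m$.

We claim that there is $v\in\mathfrak g$ for which the numbers $\tau_i=k_i^{v_i}$ are distinct. If not, then $\mathfrak g$ lies in a hyperplane $v_i\log k_i=v_j\log k_j$ with $i\ne j$. By independence, $v_i=v_j=0$ for all integer vectors in $\mathfrak g$, and so on all of $\mathfrak g$. The $i$-th and $j$-th projections of $G$ are then finite. So $\log k_i$ and $\log k_j$ are both rational, contradicting independence.

Fix a tuple $\Delta=(\Delta_i)$ with $y=\max_i|\pi\Delta_i|>0$. Let $B_\Delta$ be the closed set of points of $G$ that have a representative $\vartheta\in[0,1]^m$ with $|\sum_ik_i^{\vartheta_i}\pi\Delta_i|\le2^{-A_0n}y$. Let $\vartheta\in[0,1]^m$ represent any point of $G$, and let $x\in[0,1]$. If $\vartheta+xv$ represents a point of $B_\Delta$, then
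\[
\Big|\sum_ik_i^{\vartheta_i+\mu_i}\,\tau_i^x\,\pi\Delta_i\Big|\le2^{-A_0n}y
\]
for some $\mu$ in a fixed finite subset of $\Z^m$. Apply Fact \ref{fact:nazarov} in a coordinate where some $\pi\Delta_i$ has absolute value at least $y/\sqrt e$. It shows that these $x$ form a set of measure $O(2^{-(D+1)n})$. By Fubini's theorem and translation invariance, $B_\Delta$ has Haar measure $O(2^{-(D+1)n})$. There are $O(2^{Dn})$ tuples $\Delta$, so Fact \ref{fact:rotation} finishes the proof.
\end{proof}

\begin{thm}\label{thm:special}
Every critical subspace is special.
\end{thm}
\begin{proof}
The subspaces $0$ and $\R^D$ are special, so let $V$ be as in Section \ref{sec:growth}. Put
\[
\Lambda_n=\Big\{\Delta\in\bigcup_i\Z^{d_i}:\ |\Delta|_\infty\le R2^n,\ \ |\pi\Delta|\le2^{-(D+2)n}\Big\},
\]
and let $V^{(n)}$ be the span of $\Lambda_n$. This is a special subspace. We show that $V^{(n)}=V$ for large $n$.

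Choose a basis $v_1,\dots,v_f$ of $V^{(n)}$ from $\Lambda_n$. These are integer vectors, so $|v_1\wedge\dots\wedge v_f|\ge1$. By Cramer's rule, the coefficients of any $y\in V^{(n)}$ in this basis are $O(2^{(D-1)n}|y|)$. Therefore
\begin{equation}\label{eq:close}
|\pi y|=O(2^{-3n}|y|)\qquad\text{for all }y\in V^{(n)} .
\end{equation}
Let $U^{(n)}\subseteq V$ be the orthogonal projection of $V^{(n)}$ to $V$. For large $n$, \eqref{eq:close} gives $\dim U^{(n)}=\dim V^{(n)}$.

Apply Proposition \ref{prop:collisions} with $A=A_0+D+4$, taking $E_n$ to be the set of $n$-resonant times. For $w,w'$ in the resulting set $F$, the vectors $\Delta_i$ of \eqref{eq:lattice} satisfy
\[
\Big|\sum_ik_i^{\theta_i(t+n)}\pi\Delta_i\Big|=O(2^{-(A-1)n}).
\]
As $t+n$ is not $n$-resonant, $|\pi\Delta_i|=O(2^{-(D+3)n})$ for every $i$. So for large $n$ each $\Delta_i$ belongs to $\Lambda_n$, and $q_t(F)$ lies in one translate of $V^{(n)}$. By \eqref{eq:close}, it lies within $O(2^{-n})$ of a translate of $U^{(n)}$. Hence $M_n(U^{(n)})\ge2^{\gamma n-o(n)}$. By \eqref{eq:below}, this forces $U^{(n)}=V$. Thus $\dim V^{(n)}=\dim V$ for all large $n$.

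Now let $n$ be large, and suppose that some $v\in\Lambda_{n+1}$ lies outside $V^{(n)}$. Then $|v_1\wedge\dots\wedge v_f\wedge v|\ge1$. On the other hand, these $f+1$ vectors have norm $O(2^n)$ and lie within $2^{-(D+2)n}$ of the $f$-dimensional space $V$. So their wedge product has norm $O(2^{fn-(D+2)n})$, which is a contradiction. Therefore $V^{(n+1)}=V^{(n)}$ for all large $n$. By \eqref{eq:close}, the common value lies in $V$, and it has the same dimension as $V$.
\end{proof}

\begin{thm}[Theorem \ref{B}]\label{thm:slices}
For every subspace $L\subseteq\R^D$, the upper limit defining $\sigma(X,L)$ is a limit, and
\[
\sigma(X,L)=\rho(L)=\max_{V\text{ special}}\Big(\sum_i\sigma(X_i,V_i)-\dim V+\dim(V\cap L)\Big).
\]
If $\calK$ is a compact set of subspaces and $\sigma(X,L)<\beta'$ for all $L\in\calK$, then $N_\delta(X,L)=O(\delta^{-\beta'})$ uniformly for $L\in\calK$.
\end{thm}
\begin{proof}
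For special $V$, let $\psi(V)$ denote the expression being maximized. Apply \eqref{eq:cover} to $V\cap L\subseteq L$ and to $V\cap L\subseteq V$. With Lemma \ref{lem:compare}, this gives
\[
\psi(V)\le\liminf_{\delta\to0}\frac{\log N_\delta(X,L)}{\log(1/\delta)}\le\sigma(X,L)\le\rho(L).
\]
By Lemma \ref{lem:critical}, Theorem \ref{thm:special} and Lemma \ref{lem:compare}, we have $\rho(L)=\psi(V)$ for some special $V$. This proves the formula. The last claim follows from Lemmas \ref{lem:rho}(3) and \ref{lem:compare}.
\end{proof}

In directions transverse to all special subspaces, every slice obeys the bound that the Marstrand--Mattila slicing theorem gives for a typical one.

\begin{cor}\label{cor:generic}
Suppose that $\dim(V\cap L)=\max\{0,\dim V+\dim L-D\}$ for every special $V$. Then
\[
\sigma(X,L)=\max\{0,\ d_B(X)-(D-\dim L)\}.
\]
In particular, this holds for every line that lies in no proper special subspace.
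\end{cor}
\begin{proof}
If $V\cap L=0$, then $\psi(V)\le0=\psi(0)$. Otherwise $\psi(V)=\sigma(X,V)-(D-\dim L)$, which is at most $\psi(\R^D)=d_B(X)-(D-\dim L)$.
\end{proof}

\section{Simultaneous regularity in multiplicatively independent bases}\label{sec:apps}

We first take $d_1=\dots=d_m=d$. For a tuple $\lambda$ of nonzero reals, put
\[
L_\lambda=\{(y/\lambda_1,\dots,y/\lambda_m):y\in\R^d\}.
\]

\begin{thm}[Theorem \ref{A}]\label{thm:intersection}
The maximum $\beta$ in \eqref{eq:beta} is attained, and $\sigma(X,L_\lambda)=\beta$ for every $\lambda$. Consequently $d_B\big(\bigcap_i(\lambda_iX_i+z_i)\big)\le\beta$ for all $z_i$, and the exponent is exact in the sense of Theorem \ref{A}.
\end{thm}
\begin{proof}
Let $V=\prod_iV_i$ be special. The subspace $U=\bigcap_iV_i$ is rational, and $\dim(V\cap L_\lambda)=\dim U$. By \eqref{eq:cover}, $\sigma(X_i,V_i)-\dim V_i\le\sigma(X_i,U)-\dim U$. Hence
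\[
\sum_i\sigma(X_i,V_i)-\dim V+\dim(V\cap L_\lambda)\le\sum_i\sigma(X_i,U)-(m-1)\dim U ,
\]
with equality when every $V_i$ is $U$. The first assertion now follows from Theorem \ref{thm:slices}.

The map $y\mapsto((y-z_i)/\lambda_i)_i$ is a bi-Lipschitz map from $\R^d$ onto a translate of $L_\lambda$, and every translate arises in this way. It takes $\bigcap_i(\lambda_iX_i+z_i)$ onto the corresponding slice of $X$. Up to constant factors in $\delta$, it also matches the points within $\delta$ of every $\lambda_iX_i+z_i$ with the points of the translate within $\delta$ of $X$. Both remaining claims follow, since $N_\delta(X,L_\lambda)=\delta^{-\beta+o(1)}$.
\end{proof}

The uniformity in Theorem \ref{thm:slices} lets us count integer points. A set $S\subseteq\N^d$ is \emph{$k$-automatic} if the base-$k$ expansions of its elements, with leading zeros allowed, form a regular language. Appending infinitely many zeros to these expansions shows that, for nonempty $S$, the set
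\[
\widehat S=\{k^{-j}a:\ j\in\N,\ a\in S\cap[0,k^j)^d\}
\]
is $k$-regular.

\begin{cor}\label{cor:integers}
Let $k_1,\dots,k_m\ge2$ be pairwise multiplicatively independent, and let $S_i\subseteq\N^d$ be nonempty and $k_i$-automatic. Define $\beta$ by \eqref{eq:beta} with $X_i=\widehat S_i$. Then
\[
\big|S_1\cap\dots\cap S_m\cap[0,N)^d\big|\le N^{\beta+o(1)} .
\]
\end{cor}
\begin{proof}
Let $j_i$ be least with $k_i^{j_i}\ge N$, and put $\lambda_i=k_i^{j_i}/N\in[1,k_i]$. Each $a$ in the intersection gives a point $(k_i^{-j_i}a)_i$ of $X\cap L_\lambda$, and these points are $(RN)^{-1}$-separated. So their number is $O(N_{1/N}(X,L_\lambda))$. The subspaces $L_\lambda$ with $\lambda\in\prod_i[1,k_i]$ form a compact set. Apply Theorems \ref{thm:slices} and \ref{thm:intersection}.
\end{proof}

\begin{cor}[Theorem \ref{C}(1)]\label{cor:pascal}
Let $P$ be a nonempty finite set of primes. The number of entries in the first $N$ rows of Pascal's triangle that are divisible by no prime in $P$ is at most $N^{\beta_P+o(1)}$, where
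\[
\beta_P=\max\Big\{1,\ 2-\sum_{p\in P}\log_p\frac{2p}{p+1}\Big\}.
\]
If $\beta_P=1$, then this number is $N^{1+o(1)}$.
\end{cor}
\begin{proof}
Let $S_p$ be the set of $(a,b)\in\N^2$ with $p\nmid\binom{a+b}{a}$. By Kummer's theorem, $(a,b)\in S_p$ exactly when corresponding base-$p$ digits of $a$ and $b$ always have sum less than $p$. So $S_p$ is $p$-automatic, and
\[
d_B(\widehat S_p)=\log_p\binom{p+1}2=2-\log_p\frac{2p}{p+1}.
\]
In \eqref{eq:beta}, the subspace $\R^2$ contributes the second term in $\beta_P$, and every smaller subspace contributes at most $1$. Corollary \ref{cor:integers} gives the upper bound. The entries equal to $1$ give the lower bound $N$.
\end{proof}

For $P=\{2,3\}$ the second term is $1.21589\ldots$, and for $P=\{2,3,5\}$ it is $0.898\ldots$. The latter case shows that the intermediate subspaces in \eqref{eq:beta} cannot be omitted.

We end with curved slices. Here $X$ is again any product as in Theorem \ref{B}.

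\begin{cor}[Theorem \ref{C}(2)]\label{cor:manifold}
Let $\Gamma\subseteq\R^D$ be an embedded $C^1$ submanifold and let $\beta'\ge0$. If $\sigma(X,T_x\Gamma)\le\beta'$ for all but countably many $x\in X\cap\Gamma$, then $d_H(X\cap\Gamma)\le\beta'$. In particular, if $C$ is the middle-thirds Cantor set, then
\[
d_H\big(\{x:x,x^2,x^3\in C\}\big)=0 .
\]
\end{cor}
\begin{proof}
Let $x\in X\cap\Gamma$ be a point whose tangent space $L$ satisfies $\sigma(X,L)\le\beta'$, and fix $n\ge1$. There is a neighborhood $\Gamma'$ of $x$ in $\Gamma$ such that $y-y'$ is within $2^{-n}|y-y'|$ of $L$ for all $y,y'\in\Gamma'$. Call $w\in W(0,t)$ \emph{used} if some element of $\prod_i\Omega_i$ beginning with $w$ represents a point of $\Gamma'$.

The points of $\Gamma'$ arising from one word in $W(0,jn)$ form a set of diameter $O(2^{-jn})$. So they lie within $O(2^{-(j+1)n})$ of a translate of $L$. By \eqref{eq:concat}, each used word in $W(0,jn)$ therefore has $O(M_n(L))$ used extensions in $W(0,(j+1)n)$. It follows that
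\[
d_B(X\cap\Gamma')\le\frac{\log M_n(L)+O(1)}n .
\]
Given $\eps>0$, the right side is at most $\beta'+\eps$ for large $n$, because $\rho(L)=\sigma(X,L)$. Countably many such neighborhoods cover all but countably many points of $X\cap\Gamma$. This proves the first claim.

For the second, take $m=1$, the $3$-regular set $X=C^3$, and the curve $\Gamma=\{(x,x^2,x^3):x\in\R\}$. The tangent vector $(1,2x,3x^2)$ lies in a proper rational subspace for only countably many $x$. At every other point, Corollary \ref{cor:generic} gives $\sigma(X,T_x\Gamma)=0$, since $d_B(X)=3\log_32<2$.
\end{proof}

\begin{rmk}
Our results determine exponents. When $\beta=0$, they show that the intersection has box dimension zero, but not that it is finite, so they complement the finiteness theorem of \cite{BBG23} without implying it. Also, the translations that witness exactness in Theorem \ref{A} may depend on $\delta$. We do not claim that a single intersection has Hausdorff dimension $\beta$.
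\end{rmk}

\end{document}
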